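\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

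\begin{document}

\title[The Michor--Mumford conjecture in Lie groups]{The Michor--Mumford conjecture in diffeomorphism groups and Banach Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Michor and Mumford conjectured that the vanishing of the geodesic distance of a weak Riemannian metric is caused by unbounded positive sectional curvature. We prove this conjecture for the full, volume preserving, symplectic and Hamiltonian diffeomorphism groups of any closed manifold. The right invariant metric only has to satisfy commutator bounds, which hold for every elliptic pseudodifferential inertia operator of any real order. In fact, an upper curvature bound forces the metric to control the $L^2$ norms of a vector field and of its divergence. We also treat arbitrary connected Banach Lie groups with a weak, left invariant metric admitting the Levi-Civita covariant derivative. If the group is not abelian and the distance vanishes identically, then the curvature is unbounded. Here we locate the planes of the blow-up along the shrinking curves.
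\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Since Arnold's interpretation of ideal fluids as geodesics \cite{Arn66}, invariant Riemannian metrics on infinite dimensional Lie groups have played a central role in hydrodynamics and, more recently, in shape analysis. These metrics are usually \emph{weak}: on the tangent spaces they induce a topology coarser than that of the manifold. The geodesic distance may then be \emph{degenerate}, that is, equal to zero on some pair of distinct points. This was discovered by Eliashberg and Polterovich for Hamiltonian diffeomorphisms \cite{EP93}, and by Michor and Mumford for shape spaces and full diffeomorphism groups \cite{MM05}. It was later found for many Sobolev metrics of fractional order \cite{BBHM13,JM19,BHP20}.

Michor and Mumford proposed that short paths exist because they can cross regions of larger and larger positive curvature. For Lie groups, Magnani and Tiberio \cite{MT25} give the conjecture the following form: \emph{if an invariant weak Riemannian metric has degenerate geodesic distance, then its sectional curvature is unbounded from above}. They prove it for graded metrics on Hilbertian H-type groups, see also \cite{MT23}, and ask for an extension to more general groups.

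The evidence so far consists of examples in which the distance and the curvature are computed separately. Besides those of \cite{MM05,MT25}, we mention an $H^{1/2}$ metric on $\Diff(S^1)$, studied by Bauer, Kolev and Preston \cite{BKP16}, and the metric of the surface quasi-geostrophic equation \cite{Was16,BHP20}. Curvatures of metrics of order zero and one on flat tori are computed in \cite{KLMP13}, and the boundedness of the curvature of general $H^s$ metrics is left open in \cite{BKP16}. Recently, Lu \cite{Lu26} has approached the conjecture on Banach manifolds through Jacobi fields, assuming that geodesics exist on a whole ball of the weak norm.

In this paper we deduce information on the distance directly from a curvature bound, without using geodesics. Let $M$ be a closed connected manifold of dimension $d$. We call a scalar product on its vector fields \emph{regular} if multiplication by smooth functions and the iterated Lie derivatives of the scalar product are bounded with respect to the scalar product itself. We call it \emph{isotropic} if smooth fields of endomorphisms also act boundedly. The precise conditions are in Section~\ref{sec:regular}. They prescribe no order and no symmetry. Both are satisfied whenever the inertia operator is an elliptic pseudodifferential operator, hence by all the Sobolev metrics mentioned above.

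\begin{theorem}[The conjecture for diffeomorphism groups]\label{thm:main}
Let $G$ and its right invariant metric $\sigma$ be as in one of the following cases.
\begin{enumerate}
\item[(a)] $G$ is the identity component of $\Diff(M)$ and $\sigma$ is regular.
\item[(b)] $d\ge2$, $G$ is the identity component of the group of volume preserving, symplectic or Hamiltonian diffeomorphisms of $M$, and $\sigma$ is the restriction of a regular isotropic metric.
\end{enumerate}
If the geodesic distance of $G$ is degenerate, then the sectional curvature of $G$ is unbounded from above.
\end{theorem}

Michor and Mumford showed that one can cure the vanishing of the $L^2$ distance on $\Diff(M)$ by adding the $L^2$ norm of the divergence \cite[Section~5]{MM05}. Theorem~\ref{thm:main} holds because an upper curvature bound forces the metric to contain this very term.

\begin{theorem}[Coercivity from curvature]\label{thm:coercive}
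Let $G$ and $\sigma$ be as in Theorem~\ref{thm:main}. If the sectional curvature of $G$ is bounded from above, then there is $C>0$ such that
\begin{equation}\label{eq:coercive}
\norm{u}_{L^2}^2+\norm{\dv u}_{L^2}^2\le C\,\sigma(u,u)
\end{equation}
for every $u$ in the Lie algebra of $G$.
\end{theorem}

In case (b), inequality \eqref{eq:coercive} says that $\sigma$ dominates Arnold's kinetic energy metric. For Sobolev metrics we obtain the following consequence.

\begin{corollary}\label{cor:sobolev}
The sectional curvature of any Sobolev metric of order $s$ is unbounded from above on $\Diff(M)$ if $s<1$, and on the groups of case {\rm(b)} if $s<0$.
\end{corollary}

For $d\ge2$, the range $s<1$ is exactly the one in which the distance on $\Diff(M)$ vanishes \cite{JM19}. On the circle the distance is nondegenerate for $s>1/2$ \cite{BBHM13}, so the converse of the conjecture is false.

The main obstacle to a lower estimate in Arnold's curvature formula is a term without sign, the scalar product of the accelerations of two one-parameter subgroups. We show that the sum of the accelerations of the real and imaginary parts of a normalized wave packet stays bounded at all frequencies (Lemma~\ref{lem:key}). This makes computations with Fourier modes, in the tradition of \cite{Arn66,KLMP13,BKP16}, available for metrics that have no explicit formula. In case (a) the divergence then emerges from two commuting shears. In case (b) the curvature bound makes the norm of a Hamiltonian wave packet an almost convex function of its frequency.

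Our second result concerns the setting of \cite{MT25}, with no algebraic structure assumed on the group.

\begin{theorem}[The conjecture for Banach Lie groups]\label{thm:banach}
Let $\sigma$ be a weak, left invariant Riemannian metric on a connected Banach Lie group $G$ with Lie algebra $\g$. Assume that $\sigma$ admits the Levi-Civita covariant derivative. Then its sectional curvature is unbounded in each of the following cases.
\begin{enumerate}
\item The geodesic distance $d_\sigma$ vanishes identically and $G$ is not abelian.
\item $d_\sigma(1,g)=0$ for some $g$ such that $\Ad_g$ is not an isometry of $\sigma$.
\item $d_\sigma(1,g)=0$ for some noncentral $g$, and every $\ad_x$ has a $\sigma$-adjoint $\ad_x^\top:\g\to\g$.
\end{enumerate}
\end{theorem}

The last assumption in (3) means that Arnold's formula, as used in \cite{MT25}, applies to every plane. Under this assumption, bounded curvature confines all degeneracy to the center. Example~\ref{ex:torus} shows that the exceptions left by the theorem do occur. The relation between the shrinking curves and the planes of the blow-up is another question raised in \cite{MT25}. In the cases above, Theorem~\ref{thm:planes} answers it: a curve of small length $\ell$ carries planes with $|K|\ge c\,\ell^{-2}$, built from its velocity and from one Killing field.

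These results have limits. Theorem~\ref{thm:main} does not treat nonregular metrics or shape spaces. Theorem~\ref{thm:banach} does not determine the sign of the blow-up. It also does not contain the theorem of \cite{MT25}, where the degeneracy is central and the Levi-Civita covariant derivative does not exist.

\section{Invariant metrics and their sectional curvature}\label{sec:curvature}

Let $G$ be a Lie group with Lie algebra $\g$. A continuous scalar product $\sigma$ on $\g$ defines a left or right invariant weak Riemannian metric, again denoted by $\sigma$. The \emph{geodesic distance} $d_\sigma$ is the infimum of the lengths of piecewise smooth curves with given endpoints. The symbol $\norm{\cdot}$ without subscript always denotes the norm of $\sigma$. We extend all multilinear operations complex multilinearly, and we set $\norm{u}^2=\sigma(u,\bar u)$ for complex $u$.

For a symmetric bilinear form $\tau$ on $\g$ and $w\in\g$, we define
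\[
L_w\tau(u,v)=\tau([w,u],v)+\tau(u,[w,v]).
\]
The Jacobi identity gives
\begin{equation}\label{eq:LL}
L_{[z,w]}\tau=L_wL_z\tau-L_zL_w\tau.
\end{equation}
Suppose that the functional $w\mapsto L_w\sigma(u,v)$ is $\sigma$-bounded for all $u,v\in\g$. We can then define $U(u,v)$ and $\nabla_uv$, in the Hilbert completion of $\g$, by Koszul's formula
\begin{equation}\label{eq:koszul}
2\sigma(U(u,v),w)=L_w\sigma(u,v),\qquad \nabla_uv=\tfrac12[u,v]+U(u,v).
\end{equation}
If the Levi-Civita covariant derivative exists, then these vectors belong to $\g$. The \emph{sectional curvature} of the plane spanned by $u$ and $v$ is
\[
K=\frac{S(u,v)}{\norm{u}^2\norm{v}^2-\sigma(u,v)^2},
\]
where $S$ is given by Arnold's formula \cite{Arn66}, written as in \cite[Theorem~7.30]{Bes87}:
\begin{equation}\label{eq:arnold}
\begin{split}
S(u,v)={}&\norm{U(u,v)}^2-\sigma(U(u,u),U(v,v))-\tfrac34\norm{[u,v]}^2\\
&-\tfrac12\sigma([u,[u,v]],v)-\tfrac12\sigma([v,[v,u]],u).
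\end{split}
\end{equation}
This is the usual curvature whenever the Levi-Civita covariant derivative exists. Expanding $\norm{\nabla_vu}^2$ by \eqref{eq:koszul}, we obtain the equivalent expression
\begin{equation}\label{eq:arnold2}
S(u,v)=\norm{\nabla_vu}^2-\tfrac12L_uL_u\sigma(v,v)-\sigma(U(u,u),U(v,v)).
\end{equation}
Reversing the sign of the bracket does not change $S$. Thus the same formulas serve for left and right invariant metrics, and on diffeomorphism groups we may use the usual bracket of vector fields. If the curvature is bounded from above, there is $\kappa\ge0$ such that
\begin{equation}\label{eq:upper}
S(u,v)\le\kappa\norm{u}^2\norm{v}^2\qquad\text{for all }u,v\in\g.
\end{equation}

\section{Regular metrics on diffeomorphism groups}\label{sec:regular}

We fix an auxiliary Riemannian metric on $M$, which defines $\dv$ and the norms of $L^2$, $H^s$ and $C^N$. In case (b) we choose it so that its volume is the one preserved by $G$. A continuous scalar product $\sigma$ on the space $\X(M)$ of smooth vector fields is \emph{regular} if there is an integer $N$ with the following properties.
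\begin{enumerate}
\item[(R1)] There is $C>0$ such that $\norm{fu}\le C\norm{f}_{C^N}\norm{u}$ for all $f\in C^\infty(M)$ and $u\in\X(M)$.
\item[(R2)] For every $j\ge0$ and $z_1,\dots,z_j\in\X(M)$, there is $C>0$ such that
\[
|L_wL_{z_1}\cdots L_{z_j}\sigma(u,v)|\le C\norm{w}_{C^N}\norm{u}\norm{v}\qquad\text{for all }u,v,w\in\X(M).
\]
\end{enumerate}
It is \emph{isotropic} if (R1) also holds for smooth sections $f$ of $\operatorname{End}(TM)$. These conditions are in the spirit of Beals' description of pseudodifferential operators by commutators \cite{Bea77}.

Since $\sigma([w,u],v)=\sigma(w,[u,v])-L_u\sigma(w,v)$, condition (R2) shows that $w\mapsto L_w\sigma(u,v)$ is $\sigma$-bounded. Hence, on every subalgebra of $\X(M)$, a regular metric has a sectional curvature defined on all planes.

By a \emph{Sobolev metric of order $s\in\R$} we mean a scalar product $\int_M\langle Au,v\rangle$ whose norm is equivalent to that of $H^s$, where $A$ is a pseudodifferential operator of class $\Psi^{2s}=\Psi^{2s}_{1,0}$. Every symmetric, positive, elliptic operator of order $2s$ defines such a metric.

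\begin{proposition}\label{prop:sobolev}
Sobolev metrics of any order are regular and isotropic.
\end{proposition}

\begin{proof}
Condition (R1) for endomorphisms is standard. If the form $\tau$ is defined by $A\in\Psi^{2s}$, then $L_w\tau$ is defined by $A\ad_w+\ad_w^*A$, where the star denotes the $L^2$ adjoint. The first order operator $\ad_w$ has scalar principal symbol and $\ad_w+\ad_w^*$ has order zero. Therefore $A\ad_w+\ad_w^*A\in\Psi^{2s}$. The resulting bilinear map from the Fr\'echet spaces $\X(M)\times\Psi^{2s}$ to $\mathcal L(H^s,H^{-s})$ is separately, hence jointly, continuous. It is thus bounded by $\norm{w}_{C^N}$ times a seminorm of $A$, for a single $N$. Applying this to $\tau=L_{z_1}\cdots L_{z_j}\sigma$ gives (R2).
\end{proof}

\begin{example}
The bi-invariant $L^2$ metric on normalized Hamiltonians \cite{EP93} and the metric of the surface quasi-geostrophic equation are restrictions of Sobolev metrics of orders $-1$ and $-1/2$. The metric on the left side of \eqref{eq:coercive} is regular, although not isotropic for $d\ge2$. Indeed, by $\dv[w,u]=w(\dv u)-u(\dv w)$ and an integration by parts, each of its iterated Lie derivatives is the integral of a smooth quadratic form in $(u,\dv u)$.
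\end{example}

In the rest of this section $\sigma$ is regular. We fix a chart that identifies an open subset of $M$ with the ball $B_6\subset\R^d$, and we extend compactly supported fields by zero. We choose real functions $\chi\in C_c^\infty(B_1)$ and $\chi_1\in C_c^\infty(B_2)$, with $\chi=1$ on $B_{1/2}$ and $\chi_1=1$ near $\overline{B_1}$. We also choose $z_j\in\X(M)$ equal to $\partial_j$ on $B_5$. We write
\[
e_k(x)=e^{ik\cdot x}\quad\text{for }k\in\R^d,\qquad Q=(-\pi,\pi)^d.
\]
A \emph{wave packet} is a complex vector field $\psi e_k\xi$, with amplitude $\psi\in C_c^\infty(B_2)$, frequency $k\in\R^d$ and polarization $\xi\in\CC^d$. Constants may depend on $\sigma$, the chart and the amplitudes, but never on frequencies or polarizations.

\begin{lemma}\label{lem:basic}
The following estimates hold.
\begin{enumerate}
\item If $u$ is supported in $B_2$ and $|\theta|\le3$, then $\norm{u(\cdot+\theta)}\le C\norm{u}$.
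\item If $u$ is supported in $B_2$, then $|\int u\,dx|\le C\norm{u}$.
\item Every wave packet satisfies $\norm{\psi e_k\xi}\le C\norm{\chi e_k\xi}$.
\item If $u$ is supported in $B_1$ and $u=\sum_{l\in\Z^d}e_l\zeta_l$ on $Q$, then $\sum_l\norm{\chi_1e_l\zeta_l}^2\le C\norm{u}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $u_t=u(\cdot+t\theta)$ and $z=\sum\theta_jz_j$. For $t\in[0,1]$ we have $\partial_tu_t=[z,u_t]$, so that $\partial_t\norm{u_t}^2=L_z\sigma(u_t,\bar u_t)$. Then (1) follows from (R2) and Gronwall's lemma.

For (2), we apply (1) and (R1) to the identity
\[
\chi\int u\,dx=\int_{|\theta|\le3}\chi\,u(\cdot+\theta)\,d\theta,
\]
and we use that $\xi\mapsto\norm{\chi\xi}$ is a norm on $\CC^d$.

For (3), we split $\psi$ into finitely many functions $\psi_j$ supported in balls of radius $1/2$ and centers $\theta_j\in B_2$. Then $\psi_je_k\xi=e^{ik\cdot\theta_j}\psi_j\,(\chi e_k\xi)(\cdot-\theta_j)$, and (1) and (R1) apply again.

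Finally, since $\pi>3$, for $u$ as in (4) and $\theta\in Q$ we have
\[
\chi_1\,u(\cdot+\theta)=\sum_le^{il\cdot\theta}\chi_1e_l\zeta_l.
\]
The left side vanishes for $|\theta|\ge3$ and otherwise has norm at most $C\norm{u}$. Parseval's identity in $\theta$ gives (4).
\end{proof}

The next lemma is the main estimate. Although the bracket with a wave packet costs a power of the frequency, this loss disappears when the two frequencies are opposite.

\begin{lemma}\label{lem:key}
For all $\psi,\psi'\in C_c^\infty(B_2)$, there is $C>0$ such that
\[
|L_w\sigma(\psi e_k\xi,\psi'e_{-k}\xi')|\le C\norm{w}\,\norm{\chi e_k\xi}\,\norm{\chi e_{-k}\xi'}
\]
for all $w\in\X(M)$, $k\in\R^d$ and $\xi,\xi'\in\CC^d$.
\end{lemma}

\begin{proof}
We normalize $\xi$ and $\xi'$ so that the last two factors equal one, and we set
\[
q_{\tau,\psi,\psi'}(w)=L_w\tau(\psi e_k\xi,\psi'e_{-k}\xi'),\qquad q=q_{\sigma,\psi,\psi'}.
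\]
These functionals depend only on $w$ near the supports of $\psi$ and $\psi'$. We have $[z_j,\psi e_k\xi]=(ik_j\psi+\partial_j\psi)e_k\xi$. When we apply \eqref{eq:LL}, the terms containing $ik_j$ and $-ik_j$ cancel, and we get
\begin{equation}\label{eq:parts}
q_{\tau,\psi,\psi'}([z_j,w])=q_{L_{z_j}\tau,\psi,\psi'}(w)-q_{\tau,\partial_j\psi,\psi'}(w)-q_{\tau,\psi,\partial_j\psi'}(w).
\end{equation}
Let $\varphi\in C_c^\infty(B_2)$ equal one near both supports. For $w=\varphi e_l\zeta$ we have $[z_j,w]=il_jw$ there. Iterating \eqref{eq:parts} $m$ times, and then using (R2) and Lemma~\ref{lem:basic}(3), we find
\[
|q(\varphi e_l\zeta)|\le C_m(1+|l|)^{N-m}|\zeta|.
\]
For a general $w$, let $\zeta_l$ be the Fourier coefficients of $\varphi w$ on $Q$. Lemma~\ref{lem:basic}(2) and (R1) give $|\zeta_l|\le C\norm{\varphi e_{-l}w}\le C(1+|l|)^N\norm{w}$. Since
\[
q(w)=q(\varphi^2w)=\sum_{l\in\Z^d}q(\varphi e_l\zeta_l),
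\]
the choice $m=2N+d+1$ concludes the proof.
\end{proof}

\section{The full diffeomorphism group}\label{sec:full}

In this section $\g=\X(M)$, the metric $\sigma$ is regular, and \eqref{eq:upper} holds.

\begin{proposition}\label{prop:full}
If $d\ge2$, then \eqref{eq:coercive} holds.
\end{proposition}

\begin{proof}
\emph{Step 1: one frequency.} Let $l\in\Z^d\setminus\{0\}$, let $k=-l/2$, and let $\xi$ be a real unit vector orthogonal to $k$. The wave packet $X=\chi e_k\xi$ commutes with $\bar X$, because $e_k$ is constant in the direction $\xi$. Hence \eqref{eq:arnold} reduces to
\begin{equation}\label{eq:commuting}
4S(\re X,\im X)=\norm{U(X,X)}^2-\norm{U(X,\bar X)}^2.
\end{equation}
By Lemma~\ref{lem:key}, $\norm{U(X,\bar X)}\le C\norm{X}^2$. Then \eqref{eq:upper} yields $\norm{U(X,X)}\le C\norm{X}^2$.

We test this bound with $w=\chi_1e_l\zeta$, where $\zeta\in\CC^d$. Since $\xi\cdot l=0$, we have
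\[
[w,X]=i(k\cdot\zeta)\bar X+(\zeta\cdot\nabla\chi)e_{-k}\xi.
\]
By Lemma~\ref{lem:basic}(3), it follows that
\begin{equation}\label{eq:test}
\sigma(U(X,X),w)=\sigma([w,X],X)=\big(ik\cdot\zeta+O(|\zeta|)\big)\norm{X}^2.
\end{equation}
Dividing by $\norm{X}^2$, we obtain
\begin{equation}\label{eq:mode}
|l\cdot\zeta|\le C\big(\norm{\chi_1e_l\zeta}+|\zeta|\big)\qquad\text{for all }l\in\Z^d,\ \zeta\in\CC^d.
\end{equation}

\emph{Step 2: summation.} Let $u$ be supported in $B_1$. We apply \eqref{eq:mode} to its Fourier coefficients and sum the squares by Lemma~\ref{lem:basic}(4). The Euclidean and Riemannian divergences differ by a term of order zero, so
\begin{equation}\label{eq:garding}
\norm{\dv u}_{L^2}\le C_0\big(\norm{u}+\norm{u}_{L^2}\big).
\end{equation}
We cover $M$ by the unit balls of finitely many charts. A partition of unity and (R1) then extend \eqref{eq:garding}, with a new $C_0$, to all real or complex vector fields.

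\emph{Step 3: the $L^2$ norm.} Let $f_1,\dots,f_r$ be the components of an embedding of $M$, so that $\norm{u}_{L^2}\le C_1\sum_j\norm{df_j(u)}_{L^2}$. For $\Lambda>0$ we have
\[
\dv(e^{i\Lambda f_j}u)=e^{i\Lambda f_j}\big(\dv u+i\Lambda\,df_j(u)\big).
\]
Applying \eqref{eq:garding} to $u$ and to $e^{i\Lambda f_j}u$, and using (R1), we get
\[
\Lambda\norm{df_j(u)}_{L^2}\le C_\Lambda\norm{u}+2C_0\norm{u}_{L^2}.
\]
We sum over $j$ and choose $\Lambda=4rC_0C_1$. This gives $\norm{u}_{L^2}\le C\norm{u}$, which together with \eqref{eq:garding} proves \eqref{eq:coercive}.
\end{proof}

\begin{remark}
For a Sobolev metric of order $s<1$, take $\zeta=k/|k|$ in \eqref{eq:test}. Then \eqref{eq:commuting} shows that, for large $|k|$, the plane spanned by the two shears $\chi\cos(k\cdot x)\xi$ and $\chi\sin(k\cdot x)\xi$ has curvature at least $c|k|^{2-2s}$.
\end{remark}

On the circle there are no shears, and the negative terms of \eqref{eq:arnold} have to be taken into account.

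\begin{proposition}\label{prop:circle}
If $M=\R/2\pi\Z$, then \eqref{eq:coercive} holds.
\end{proposition}

\begin{proof}
We identify $e_k$ with the field $e^{ikx}\partial_x$, so that $[e_k,e_l]=i(l-k)e_{k+l}$, and we set $a_k=\norm{e_k}^2=a_{-k}$. The arguments of Section~\ref{sec:regular} apply without cutoffs. Rotations are uniformly bounded, and averaging over them gives
\begin{equation}\label{eq:rot}
\sum_ka_k|\hat u(k)|^2\le C\norm{u}^2.
\end{equation}
For $u=e_{-l}w$, this and (R1) yield $|\hat w(l)|\le C(1+|l|)^N\norm{w}$. Moreover, \eqref{eq:LL} gives $(il)^mL_{e_l}\sigma(e_k,e_{-k})=L_{e_l}L_{e_0}^m\sigma(e_k,e_{-k})$. Summing over $l$ as in Lemma~\ref{lem:key}, we obtain
\begin{equation}\label{eq:keycircle}
\norm{U(e_k,e_{-k})}\le Ca_k.
\end{equation}

Let $k\ge1$, $u=\re e_k$ and $v=\im e_k$. Since $L_{e_0}^2\sigma(e_k,e_{-k})=0$, formulas \eqref{eq:arnold2} and \eqref{eq:keycircle} give
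\[
S(e_0,u)+S(e_0,v)\ge\norm{\nabla_{e_k}e_0}^2-Ca_k.
\]
By \eqref{eq:koszul}, $\sigma(\nabla_{e_k}e_0,e_{-k})=ika_0$. Thus \eqref{eq:upper} implies $k^2a_0^2/a_k\le Ca_k$, and $a_k\to\infty$.

Next, $[u,v]=ke_0$, $[u,[u,v]]=k^2v$ and $[v,[v,u]]=k^2u$. Hence
\[
4S(u,v)=\norm{U(e_k,e_k)}^2-\norm{U(e_k,e_{-k})}^2-3k^2a_0-2k^2a_k.
\]
As $\sigma(U(e_k,e_k),e_{-2k})=3ika_k$, the first term is at least $9k^2a_k^2/a_{2k}$. With $\beta_k=k^2/a_k$, we deduce from \eqref{eq:upper} and \eqref{eq:keycircle} that
\[
\tfrac94\,\beta_{2k}\le(2+3a_0/a_k)\,\beta_k+C.
\]
Since $a_k\to\infty$ and $2<9/4$, the sequence $\beta_{2^j}$ is bounded. Finally, (R2) gives
\[
|(k-1)a_{k+1}-(k+2)a_k|=|L_{e_1}\sigma(e_k,e_{-k-1})|\le C(a_k+a_{k+1}),
\]
so that $a_{k+1}\ge(1-C/k)a_k$ for large $k$. Therefore $a_k\ge ck^2$ for all $k$, and \eqref{eq:rot} proves the claim.
\end{proof}

\section{Volume preserving and Hamiltonian diffeomorphisms}\label{sec:ham}

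We now assume that $G$ and $\sigma$ are as in case (b), and that \eqref{eq:upper} holds on the Lie algebra $\g$ of $G$. The symbols $U$, $\nabla_uv$ and $S$ refer to $\g$, while $\sigma$ is defined on all of $\X(M)$.

We choose a chart in which the volume form, or the symplectic form, is a constant multiple of the standard one. There is then a constant skew-symmetric matrix $\Omega$ such that
\[
V(f)=\Omega\nabla f\in\g\qquad\text{for all real }f\in C_c^\infty(B_6),
\]
and $\nu_1\cdot\Omega\nu_2=1$ for two coordinate unit vectors $\nu_1,\nu_2$. In the volume preserving case we take $\Omega$ of rank two. We have
\begin{equation}\label{eq:poisson}
[V(f),V(f')]=V(\Omega\nabla f\cdot\nabla f').
\end{equation}
Let $\Pi=\spn\{\nu_1,\nu_2\}$. We introduce the weights
\[
n(k)=\norm{\chi e_k\nu_1}\quad(k\in\R^d),\qquad b(k)=\norm{\chi e_k\Omega k}^2\quad(k\in\Pi).
\]
Both are even. By isotropy and Lemma~\ref{lem:basic}(3),
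\begin{equation}\label{eq:iso}
\norm{\chi e_k\zeta}\ge c|\zeta|n(k),\qquad\norm{\psi e_k\zeta}\le C|\zeta|n(k).
\end{equation}
In particular, $b(k)$ is comparable to $|k|^2n(k)^2$. Our aim is to bound $n$ from below. For vector fields, the symbol $O$ refers to the norm of $\sigma$.

\begin{lemma}\label{lem:slow}
For $k\ne0$ we have $|\nabla\log n(k)|\le C/|k|$. For $k\in\Pi\setminus\{0\}$ we also have $|\nabla\log b(k)|\le C/|k|$ and
\begin{equation}\label{eq:shift}
\sigma(\chi^2e_{-k}\Omega k,\chi_1e_k\Omega k)=b(k)\big(1+O(|k|^{-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(B_2)$ be real, $z=fk/|k|^2$ and $X=\psi e_{\pm k}\zeta$. By \eqref{eq:iso},
\[
[z,X]=\pm ifX+O(|\zeta|n(k)/|k|).
\]
Since $\norm{z}_{C^N}\le C/|k|$, condition (R2) shows that $X=\psi e_k\zeta$ and $X'=\psi'e_{-k}\zeta$, with $\zeta$ real, satisfy
\begin{equation}\label{eq:commutator}
|\sigma(fX,X')-\sigma(X,fX')|\le C|\zeta|^2n(k)^2/|k|.
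\end{equation}
The choice $f=\psi'=\chi$, $\psi=\chi_1$, $\zeta=\Omega k$ gives \eqref{eq:shift}. For $f=x_j\chi_1$ and $\psi=\psi'=\chi$, the left side of \eqref{eq:commutator} is the modulus of $\partial_{k_j}\norm{\chi e_k\zeta}^2$. This proves the estimate for $n$. It also proves the one for $b$, because differentiating the polarization $\Omega k$ only adds $O(|k|n(k)^2)$.
\end{proof}

The curvature bound becomes a second difference inequality for $b$ along a ray.

\begin{lemma}\label{lem:difference}
There is $C_1>0$ with the following property. Let $t\ge16$ satisfy $b(t\nu_1)\le t^2$, and set $h(s)=b(st\nu_1)/b(t\nu_1)$. Then
\begin{equation}\label{eq:difference}
h(s+\eta)+h(s-\eta)-2h(s)\ge\sum_\pm\frac{\big(h(s\pm\eta)-h(s)+h(\eta)\big)^2}{4h(s\pm\eta)}-\eta^{-C_1}t^{-1/2}
\end{equation}
whenever $t^{-1/4}\le\eta\le1/2$ and $2\eta\le s\le2$.
\end{lemma}

\begin{proof}
We write $O_*(\alpha)$ for a quantity bounded by $\eta^{-C}\alpha$, with $C$ independent of $t$, $s$ and $\eta$. As $\eta\le1/2$, this absorbs multiplicative constants. We set
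\[
\beta^2=b(t\nu_1),\qquad k=st\nu_1,\qquad l=\eta t\nu_1+\sqrt t\,\nu_2,\qquad p=k\cdot\Omega l=st^{3/2},
\]
and $h_\pm=h(s\pm\eta)$. Note that $t=O_*(pt^{-1/2})$. The frequencies $k$, $l$, $k\pm l$ and their opposites have length between $\eta t$ and $3t$. For any such frequency $m$, Lemma~\ref{lem:slow} gives $n(m)=O_*(\beta/t)$, hence
\begin{equation}\label{eq:V}
V(\psi e_m)=i\psi e_m\Omega m+O_*(\beta/t)=O_*(\beta).
\end{equation}
The same lemma shows that $h_\pm$, $h(s)$, $h(\eta)$ and their inverses are $O_*(1)$, and that
\begin{equation}\label{eq:radial}
b(k\pm l)=\beta^2\big(h_\pm+O_*(t^{-1/2})\big),\qquad b(l)=\beta^2\big(h(\eta)+O_*(t^{-1/2})\big).
\end{equation}

Let $Z=V(\chi_1e_l)$, $E_m=V(\chi e_m)$ and $E=E_k$. We add \eqref{eq:arnold2} over $u\in\{\re Z,\im Z\}$ and $v\in\{\re E,\im E\}$. By \eqref{eq:upper},
\begin{equation}\label{eq:four}
\begin{split}
\norm{\nabla_EZ}^2+\norm{\nabla_E\bar Z}^2\le{}&\tfrac12(L_ZL_{\bar Z}+L_{\bar Z}L_Z)\sigma(E,\bar E)\\
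&+2\sigma(U(Z,\bar Z),U(E,\bar E))+2\kappa\norm{Z}^2\norm{E}^2.
\end{split}
\end{equation}
Each of $Z$ and $E$ is a sum of $d+1$ wave packets with a common frequency. By Lemma~\ref{lem:key}, the second line of \eqref{eq:four} is therefore $O_*(\beta^4)$. This is $O_*(p^2\beta^2t^{-1})$, because $\beta\le t$.

For $\psi$ supported in $B_1$ and $m\in k+\Z l$, formula \eqref{eq:poisson} reads
\begin{equation}\label{eq:brackets}
\begin{split}
[Z,V(\psi e_m)]&=-V\big((p\psi-i\Omega l\cdot\nabla\psi)e_{m+l}\big),\\
[\bar Z,V(\psi e_m)]&=V\big((p\psi-i\Omega l\cdot\nabla\psi)e_{m-l}\big).
\end{split}
\end{equation}
Thus $[Z,E]=-pE_{k+l}$ and $[\bar Z,E]=pE_{k-l}$, up to $O_*(p\beta t^{-1/2})$. Likewise, $[\bar Z,[Z,E]]$ and $[Z,[\bar Z,E]]$ equal $-p^2E$, up to $O_*(p^2\beta t^{-1/2})$. With \eqref{eq:V} and \eqref{eq:radial}, we obtain
\begin{equation}\label{eq:second}
\tfrac12(L_ZL_{\bar Z}+L_{\bar Z}L_Z)\sigma(E,\bar E)=p^2\beta^2\big(h_++h_--2h(s)+O_*(t^{-1/2})\big).
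\end{equation}

To estimate the left side of \eqref{eq:four}, we test with $W=\bar E_{k+l}$. By \eqref{eq:koszul},
\[
2\sigma(\nabla_EZ,W)=\sigma([E,Z],W)+\sigma(E,[W,Z])+\sigma([W,E],Z).
\]
Up to $O_*(p\beta t^{-1/2})$, formulas \eqref{eq:brackets} and \eqref{eq:poisson} give
\[
[E,Z]=pE_{k+l},\qquad[W,Z]=-p\bar E,\qquad[W,E]=pV(\chi^2e_{-l}).
\]
Set $A_\pm=h_\pm-h(s)+h(\eta)$. Using \eqref{eq:V}, \eqref{eq:radial}, and \eqref{eq:shift} for the third term, we find
\[
2\sigma(\nabla_EZ,W)=p\beta^2\big(A_++O_*(t^{-1/2})\big),\qquad\norm{W}^2=\beta^2\big(h_++O_*(t^{-1/2})\big).
\]
For real $\theta$ we have $\norm{\nabla_EZ}^2\ge2\theta\re\sigma(\nabla_EZ,W)-\theta^2\norm{W}^2$. The choice $\theta=pA_+/(2h_+)$ gives
\[
\norm{\nabla_EZ}^2\ge p^2\beta^2\Big(\frac{A_+^2}{4h_+}+O_*(t^{-1/2})\Big).
\]
Replacing $l$ by $-l$ gives the same bound for $\nabla_E\bar Z$, with $A_-$ and $h_-$. Inserting these bounds and \eqref{eq:second} into \eqref{eq:four} proves \eqref{eq:difference}.
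\end{proof}

Without its error term, \eqref{eq:difference} is an equality for $h(s)=s^2$, which corresponds to the $L^2$ metric. We now show that no slower growth is possible.

\begin{lemma}\label{lem:dyadic}
Let $r(t)=b(t\nu_1)^{1/2}/t$. There are $\gamma,C,t_0>0$ such that
\[
r(t/2)\le(1+Ct^{-\gamma})\,r(t)\qquad\text{whenever }t\ge t_0\text{ and }r(t)\le1.
\]
\end{lemma}

\begin{proof}
Let $h$ be as in Lemma~\ref{lem:difference} and let $g=\sqrt h$. Since $r(t/2)=2g(1/2)r(t)$, we have to prove that $g(1/2)\le1/2+Ct^{-\gamma}$. We know that $h(1)=1$ and, by Lemma~\ref{lem:slow}, that
\begin{equation}\label{eq:hslow}
|sh'(s)|\le Ch(s).
\end{equation}
Set $\delta=1/(2C_1+8)$. For $\eta\ge t^{-\delta}$, the error term in \eqref{eq:difference} is at most $\eta^4$. Let $P\ge2$ be an integer, to be fixed independently of $t$. For large $t$, let $\ep^{-1}$ be the largest even integer with $\ep^P\ge t^{-\delta}$.

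We first apply \eqref{eq:difference} with $\eta=\ep$ and add over $s=1,1+\ep,\dots,2-\ep$. By \eqref{eq:hslow}, on $[1/2,2]$ the function $h$ is uniformly Lipschitz and lies between two positive constants. The left sides telescope, so
\[
C\ep\ge c\,\ep^{-1}\max\{h(\ep)-C\ep,0\}^2-\ep^3.
\]
It follows that $g(\ep)\le C\sqrt\ep$.

Next we take $\eta=\ep^P$ and $s\in[\ep+\eta,1-\eta]$. We write $g(s\pm\eta)=\alpha\pm\alpha'$. In the notation of the previous proof, the Cauchy--Schwarz inequality gives
\[
\sum_\pm\frac{A_\pm^2}{4h_\pm}\ge\frac{(A_+-A_-)^2}{4(h_++h_-)}=\frac{2\alpha^2\alpha'^2}{\alpha^2+\alpha'^2}.
\]
Hence \eqref{eq:difference} implies $g(s)^2\le\alpha^2+\alpha'^4/\alpha^2+\eta^4$. By \eqref{eq:hslow}, we have $\alpha\ge\ep^C$ and $|\alpha'|\le\ep^{-C}\eta$. Therefore
\[
g(s)\le\tfrac12\big(g(s+\eta)+g(s-\eta)\big)+\ep^{-C_2}\eta^4,
\]
with $C_2$ independent of $P$ and $t$. We fix $P$ with $2P\ge C_2+1$, so that the last term is at most $\ep\eta^2$. Then $g(s)+\ep s^2$ is convex on the grid $\eta\Z\cap[\ep,1]$, which contains $\ep$, $1/2$ and $1$. We conclude that
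\[
g(1/2)\le g(\ep)+\ep^3+\tfrac12(1+\ep)\le\tfrac12+C\sqrt\ep.
\]
This is the claim, with $\gamma=\delta/(2P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coercive}]
Case (a) is given by Propositions~\ref{prop:full} and~\ref{prop:circle}. In case (b), Lemma~\ref{lem:dyadic} shows that, for large $j$,
\[
r(2^j)\ge\min\big\{1,\,(1+C2^{-j\gamma})^{-1}r(2^{j-1})\big\}.
\]
The product of the numbers $1+C2^{-j\gamma}$ converges, so $\inf_{j\ge0}r(2^j)>0$. Since $r(t)$ is comparable to $n(t\nu_1)$, the gradient estimate of Lemma~\ref{lem:slow} gives $n(k)\ge c$ for $|k|\ge1$. Also $n(0)>0$. Let $u\in\X(M)$ be supported in $B_1$, with Fourier coefficients $\zeta_l$. By \eqref{eq:iso}, (R1) and Lemma~\ref{lem:basic}(4),
\[
\norm{u}_{L^2}^2\le C\sum_l|\zeta_l|^2\le C\sum_l\norm{\chi e_l\zeta_l}^2\le C\sum_l\norm{\chi_1e_l\zeta_l}^2\le C\norm{u}^2.
\]
A partition of unity extends this estimate to $\X(M)$. As $\dv u=0$ on $\g$, we have proved \eqref{eq:coercive}.
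\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the curvature is bounded from above, so that \eqref{eq:coercive} holds. We conclude by the argument of \cite[Section~5]{MM05}. Let $\phi_t$ be a curve in $G$ with $\partial_t\phi_t=u_t\circ\phi_t$. For $f,h\in C^\infty(M)$ we have
\[
\Big|\frac d{dt}\int_Mf\cdot(h\circ\phi_t^{-1})\Big|=\Big|\int_M\dv(fu_t)\,(h\circ\phi_t^{-1})\Big|\le C\norm{f}_{C^1}\norm{h}_{C^0}\norm{u_t}.
\]
Thus the functions $\phi\mapsto\int_Mf\cdot(h\circ\phi^{-1})$ are Lipschitz for $d_\sigma$. They separate the points of $G$, hence $d_\sigma$ is nondegenerate.
\end{proof}

Corollary~\ref{cor:sobolev} follows from Theorem~\ref{thm:coercive} and Proposition~\ref{prop:sobolev}. Indeed, as $t\to\infty$, inequality \eqref{eq:coercive} fails on $\chi e_{t\nu_1}\nu_1$ if $s<1$, and on $V(\chi e_{t\nu_1})$ if $s<0$.

\section{Blow-up of the sectional curvature in Banach Lie groups}\label{sec:banach}

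Let $G$ and $\sigma$ be as in Theorem~\ref{thm:banach}, and let $\norm{\cdot}_\g$ be the Banach norm of $\g$. We combine two classical tools. The first is Kostant's differential equation for a Killing field and its derivative \cite{Kos55}, which holds along every curve. The second is the following theorem of Krein and Lax \cite{Kre98,Lax54}, whose short proof we recall.

\begin{lemma}\label{lem:lax}
Every $\sigma$-skew-symmetric linear map $T:\g\to\g$ is bounded, both for $\norm{\cdot}_\g$ and for $\norm{\cdot}$.
\end{lemma}

\begin{proof}
If $x_n\to0$ and $Tx_n\to w$ in $\g$, then $\norm{w}^2=-\lim\sigma(x_n,Tw)=0$. By the closed graph theorem, $T$ has a finite Banach operator norm $\Lambda$. For $\norm{x}=1$ we have $\norm{T^nx}^2=|\sigma(T^{2n}x,x)|\le\norm{T^{2n}x}$. Hence
\[
\norm{Tx}\le\norm{T^{2^j}x}^{2^{-j}}\le\Lambda\,(C\norm{x}_\g)^{2^{-j}},
\]
and we let $j\to\infty$.
\end{proof}

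By assumption $\nabla_xy\in\g$ for all $x,y\in\g$. By \eqref{eq:koszul}, each $\nabla_x$ is skew-symmetric and $\nabla_xy-\nabla_yx=[x,y]$. Lemma~\ref{lem:lax} then shows that $\nabla$ is separately, hence jointly, continuous on $\g\times\g$. The curvature tensor is
\[
R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}.
\]
By polarization, there is an absolute constant $C_*$ such that, if $|K|\le\kappa$ on all planes in the span of $x_1,\dots,x_4$, then
\begin{equation}\label{eq:polar}
|\sigma(R(x_1,x_2)x_3,x_4)|\le C_*\kappa\,\norm{x_1}\norm{x_2}\norm{x_3}\norm{x_4}.
\end{equation}

Let $\gamma:[0,1]\to G$ be a piecewise smooth curve starting at the unit element, and let $y\in\g$. In the left trivialization, the velocity of $\gamma$ and the right invariant Killing field generated by $y$ are
\[
u(t)=\gamma(t)^{-1}\dot\gamma(t),\qquad Y(t)=\Ad_{\gamma(t)^{-1}}y.
\]
The linear equation $\dot P=P\nabla_u$, $P(0)=\mathrm{Id}$, has a solution in the invertible operators on $\g$. Each $P(t)$ is an isometry of $\sigma$, namely the parallel transport back to the unit element. We set $v=Pu$ and $J=PY$. We denote by $\kappa(\gamma,y)\in[0,\infty]$ the supremum of $|K|$ over the planes contained in one of the spaces
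\[
P(r)^{-1}\spn\{v(r),J(r),v(s),J(t)\},\qquad r,s,t\in[0,1].
\]
Each of these is spanned by two velocities of $\gamma$ and two values of the Killing field, transported to a common point.

\begin{theorem}[Planes of the blow-up]\label{thm:planes}
Let $\gamma_n$ be curves from the unit element to $g\in G$, with lengths $\ell_n\to0$, and let $y\in\g$. Assume one of the following conditions:
\begin{enumerate}
\item[(i)] $\norm{\Ad_{g^{-1}}y}\ne\norm{y}$;
\item[(ii)] $\Ad_{g^{-1}}y\ne y$, and $\ad_x^\top:\g\to\g$ exists for every $x\in\g$.
\end{enumerate}
Then $\liminf_{n\to\infty}\ell_n^2\,\kappa(\gamma_n,y)>0$.
\end{theorem}

\begin{proof}
We first consider a single curve $\gamma$ of length $\ell$, such that $\rho=C_*\ell^2\kappa(\gamma,y)\le1$. Set $A=P\nabla_YP^{-1}$. Since $\dot Y=-[u,Y]$, we obtain Kostant's equations
\[
\dot J=P(\nabla_uY-[u,Y])=Av,\qquad\dot A=P\big([\nabla_u,\nabla_Y]-\nabla_{[u,Y]}\big)P^{-1}=PR(u,Y)P^{-1}.
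\]
Integrating twice, we get
\[
J(t)-y=\int_0^t\nabla_yv(s)\,ds+\int_0^t\!\!\int_0^sP(r)R(u(r),Y(r))P(r)^{-1}v(s)\,dr\,ds.
\]
By Lemma~\ref{lem:lax}, the operator $\nabla_y$ has a finite norm $\lambda$ with respect to $\sigma$. Let $m=\max_t\norm{Y(t)}$. We take the scalar product with $J(t')$ and use \eqref{eq:polar}, obtaining
\[
|\sigma(J(t)-y,J(t'))|\le\big(\lambda\ell+\tfrac12\rho m\big)\norm{J(t')}\qquad\text{for all }t,t'\in[0,1].
\]
The choices $t'=t$ and $t'=0$ give
\begin{equation}\label{eq:killing}
\big|\norm{Y(t)}-\norm{y}\big|\le\lambda\ell+\tfrac12\rho m,\qquad\text{hence}\qquad m\le2(\norm{y}+\lambda\ell).
\end{equation}

Suppose now that $\ell_n^2\kappa(\gamma_n,y)\to0$ along a subsequence. By \eqref{eq:killing}, the corresponding maxima $m_n$ are bounded and $\norm{\Ad_{g^{-1}}y}=\norm{y}$. This contradicts (i).

Under (ii), fix $z\in\g$. The linear map $Tx=\ad_x^\top z$ is skew-symmetric, because $\sigma(Tx,x)=\sigma(z,[x,x])=0$. By Lemma~\ref{lem:lax}, it has a finite norm $\lambda_z$ with respect to $\sigma$. Along $\gamma_n$ we have
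\[
\frac d{dt}\sigma(Y,z)=\sigma([Y,u],z)=\sigma(u,TY).
\]
Therefore $|\sigma(\Ad_{g^{-1}}y-y,z)|\le\lambda_zm_n\ell_n\to0$. As $z$ is arbitrary, this contradicts (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banach}]
Since $G$ is connected, $g$ is central if and only if $\Ad_g=\mathrm{Id}$. Thus cases (2) and (3) follow from Theorem~\ref{thm:planes}. Suppose that $d_\sigma$ vanishes identically and that the curvature is bounded. By case (2), every $\Ad_g$ is an isometry. Then every $\ad_x$ is skew-symmetric, so $\ad_x^\top=-\ad_x$ exists. By case (3), every element is central, that is, $G$ is abelian.
\end{proof}

We end with two examples. The first shows that noncentral degeneracy occurs under all the assumptions of Theorem~\ref{thm:banach}.

\begin{example}
Let $\g$ be the Hilbert space with orthogonal basis $D,Z,E_n,F_n,H_n$, $n\ge1$. We give $D$ and $Z$ Hilbert norm one, and $E_n,F_n,H_n$ Hilbert norm $n^3$. Let $\sigma$ make this basis orthonormal. We set
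\[
[E_n,F_n]=n^3H_n,\qquad[E_n,H_n]=Z,
\]
we let $\ad_D$ multiply $E_n,F_n,H_n,Z$ by $1,1,2,3$, and we let the other pairs of basis vectors commute. The weights make both the bracket and $(x,y)\mapsto\ad_x^\top y$ continuous from $\g\times\g$ to $\g$. The group $G$ is the semidirect product of $\R$ with a nilpotent group of step three. With $a=E_n/n$ and $b=F_n/n$, we have $[a,[a,b]]=Z$. Hence $\exp Z$ is an iterated group commutator, with ten factors among $\exp(\pm a)$ and $\exp(\pm b)$. It follows that $d_\sigma(1,\exp Z)\le10/n$ for all $n$, while $\Ad_{\exp Z}D=D-3Z$.
\end{example}

The second example uses a discrete subgroup that is dense in a weaker topology, a familiar device, see \cite{Sid77}.

\begin{example}\label{ex:torus}
Consider $\ell^1$, with its standard basis $\epsilon_n$ and $\sigma(x,y)=\sum2^{-n}x_ny_n$. We choose $q_n\in\spn\{\epsilon_1,\dots,\epsilon_{n-1}\}$ so that every finitely supported rational vector occurs infinitely often. Let $\Gamma$ be the subgroup generated by the vectors $q_n+\epsilon_n$. The last nonzero coordinate of any nonzero element of $\Gamma$ is an integer, so $\Gamma$ is discrete. It is $\sigma$-dense, because $\norm{\epsilon_n}\to0$. Therefore $\mathbb T=\ell^1/\Gamma$ is a flat, geodesically complete Banach Lie group whose distance vanishes identically. This is why abelian groups are excluded in case (1), and central elements in case (3).

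Choosing $\alpha(\epsilon_n)\in(0,2\pi]$ inductively, we find a nonzero continuous functional $\alpha$ on $\ell^1$ with $\alpha(\Gamma)\subset2\pi\Z$. Let $\mathbb T$ act on the Euclidean plane $\CC$ by $e^{i\alpha}$, and give $\mathbb T\ltimes\CC$ the orthogonal sum of the two scalar products. The Levi-Civita covariant derivative is $\nabla_{(x,v)}(x',v')=(0,i\alpha(x)v')$, and it is flat. The elements of $\mathbb T$ are at distance zero from the unit element, and they are not all central. Hence the assumption on $\ad_x^\top$ cannot be removed from case (3).
\end{example}

\begin{thebibliography}{99}

\bibitem{Arn66} V.~Arnold, Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits, \emph{Ann. Inst. Fourier} 16 (1966), 319--361.

\bibitem{BBHM13} M.~Bauer, M.~Bruveris, P.~Harms and P.~W.~Michor, Geodesic distance for right invariant Sobolev metrics of fractional order on the diffeomorphism group, \emph{Ann. Global Anal. Geom.} 44 (2013), 5--21.

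\bibitem{BHP20} M.~Bauer, P.~Harms and S.~C.~Preston, Vanishing distance phenomena and the geometric approach to SQG, \emph{Arch. Ration. Mech. Anal.} 235 (2020), 1445--1466.

\bibitem{BKP16} M.~Bauer, B.~Kolev and S.~C.~Preston, Geometric investigations of a vorticity model equation, \emph{J. Differential Equations} 260 (2016), 478--516.

\bibitem{Bea77} R.~Beals, Characterization of pseudodifferential operators and applications, \emph{Duke Math. J.} 44 (1977), 45--57.

\bibitem{Bes87} A.~L.~Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{EP93} Y.~Eliashberg and L.~Polterovich, Bi-invariant metrics on the group of Hamiltonian diffeomorphisms, \emph{Internat. J. Math.} 4 (1993), 727--738.

\bibitem{JM19} R.~L.~Jerrard and C.~Maor, Vanishing geodesic distance for right-invariant Sobolev metrics on diffeomorphism groups, \emph{Ann. Global Anal. Geom.} 55 (2019), 631--656.

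\bibitem{KLMP13} B.~Khesin, J.~Lenells, G.~Misio{\l}ek and S.~C.~Preston, Curvatures of Sobolev metrics on diffeomorphism groups, \emph{Pure Appl. Math. Q.} 9 (2013), 291--332.

\bibitem{Kos55} B.~Kostant, Holonomy and the Lie algebra of infinitesimal motions of a Riemannian manifold, \emph{Trans. Amer. Math. Soc.} 80 (1955), 528--542.

\bibitem{Kre98} M.~G.~Krein, Compact linear operators on functional spaces with two norms (English translation), \emph{Integral Equations Operator Theory} 30 (1998), 140--162.

\bibitem{Lax54} P.~D.~Lax, Symmetrizable linear transformations, \emph{Comm. Pure Appl. Math.} 7 (1954), 633--647.

\bibitem{Lu26} Y.~Lu, Vanishing geodesic distance phenomenon and boundedness of curvatures, arXiv:2611.20941 (2026).

\bibitem{MT23} V.~Magnani and D.~Tiberio, On the Michor--Mumford phenomenon in the infinite dimensional Heisenberg group, arXiv:2106.14098.

\bibitem{MT25} V.~Magnani and D.~Tiberio, The Michor--Mumford conjecture in Hilbertian H-type groups, \emph{J. Geom. Anal.} 35 (2025), no.~3; arXiv:2404.04583.

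\bibitem{MM05} P.~W.~Michor and D.~Mumford, Vanishing geodesic distance on spaces of submanifolds and diffeomorphisms, \emph{Doc. Math.} 10 (2005), 217--245.

\bibitem{Sid77} S.~J.~Sidney, Weakly dense subgroups of Banach spaces, \emph{Indiana Univ. Math. J.} 26 (1977), 981--986.

\bibitem{Was16} P.~Washabaugh, The SQG equation as a geodesic equation, \emph{Arch. Ration. Mech. Anal.} 222 (2016), 1269--1284.

\end{thebibliography}

\end{document}
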